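# THE LEVI FORM AND BOUNDARIES OF VARIETIES IN KÄHLER MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT  Let $M$ be a compact connected strictly pseudoconvex CR manifold of dimension $2p-1\ge 3$, embedded in a compact Kähler manifold $X$. We prove that $M$ is the boundary of a $p$-dimensional complex variety in $X$. Consequently, a compact strictly pseudoconvex CR three-manifold which embeds in a projective space, or in any compact Kähler manifold, embeds in some $\mathbb C^N$. For $M$ to bound it is in fact enough that $X$ be complete and that the trace of the Levi form be positive, and the volume of the variety then satisfies a sharp bound in terms of $M$. In projective space this shows that such manifolds always satisfy the argument principle.

## 1. Introduction and the main result

J. Globevnik [Gl] showed that winding numbers alone decide whether a continuous function on the boundary of a finitely connected planar domain extends holomorphically. His theorem belongs to a line of work begun by H. Alexander and J. Wermer [AW]. There the graph of the function is replaced by a compact oriented manifold $M\subset\mathbb C^n$ of dimension $2p-1$, and winding numbers by linking numbers with algebraic varieties. The question behind this work is which manifolds $M$ are boundaries of complex varieties. It is necessary that $M$ be *maximally complex*, that is, that each of its tangent spaces contain a complex subspace of dimension $p-1$. For connected $M\subset \mathbb C^n$ and $p\ge2$ this is also sufficient, up to orientation, by a theorem of F. R. Harvey and H. B. Lawson [HL1].

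In projective space it is not sufficient. P. Dolbeault and G. Henkin [DH] and T.-C. Dinh [D] found criteria in terms of the linear sections of $M$. Harvey and Lawson [HL2] formulated a projective argument principle, a lower bound for linking numbers which every boundary satisfies. They studied the converse for real-analytic $M$, under a hypothesis on projective hulls. These conditions are global. As far as we know, it has been undecided whether they can fail for a strictly pseudoconvex $M$, even in $\mathbb P^3$.

The critical dimension is three. In higher dimensions every compact strictly pseudoconvex CR manifold embeds in some $\mathbb C^N$ [BM], while in dimension three H. Rossi [Ro] gave examples which do not. F. Sarkis [Sa1] showed that these examples do not embed in projective space either, and later proved

**Theorem 1.0** [Sa2] *A compact connected strictly pseudoconvex CR manifold which is embedded in a compact Kähler manifold embeds in some $\mathbb C^N$, provided that it carries a nonconstant CR function.*

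We show that the last assumption is not needed. Throughout, $p\ge 2$, smooth means $C^\infty$, and strictly pseudoconvex manifolds are of hypersurface type. We say that an oriented manifold $M\subset X$ of dimension $2p-1$ *bounds* $V$ if $V$ is a closed complex subvariety of $X\setminus M$, of pure dimension $p$ and finite volume, and $d[V]=[M]$ as currents on $X$. Our main result is

**THEOREM 1.1** *Let $M$ be a smooth compact connected strictly pseudoconvex CR submanifold of dimension $2p-1\ge3$ of a compact Kähler manifold $X$. Then $M$, suitably oriented, bounds a variety in $X$. Moreover, $M$ admits a CR embedding in some $\mathbb C^N$.*

We shall use only the trace of the Levi form. Let $M$ be a compact oriented maximally complex submanifold of a Kähler manifold $(X,\omega)$. Choose a real one-form $\theta$ on $M$ which annihilates the complex tangent spaces and for which $\mu=\theta\wedge\omega^{p-1}$ is a positive volume form. Define the *Levi curvature* $H$ by
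$$\theta\wedge d\theta\wedge\omega^{p-2}=H\,\theta\wedge\omega^{p-1}\quad\text{on } M .$$
Thus $H$ is the mean of the eigenvalues of the Levi form. Multiplying $\theta$ by a positive function multiplies both $H$ and $\mu$ by that function. So the sign of $H$ does not depend on $\theta$, and when $H>0$ neither does
$$\Lambda(M)=\int_M \frac{\mu}{H}.$$
A strictly pseudoconvex $M$ has an orientation for which $H>0$.

**THEOREM 1.2** *Let $(X,\omega)$ be a complete Kähler manifold and let $M\subset X$ be a smooth compact connected oriented maximally complex submanifold of dimension $2p-1\ge3$.*

*(a) If $H>0$ then $M$ bounds a variety $V$ such that $\int_V\omega^p\le\Lambda(M)$.*

*(b) If $H\ge0$, $H\not\equiv0$, and $M$ lies in a locally closed complex submanifold of $X$ of dimension $p$, then $M$ bounds a variety.*

Every real-analytic maximally complex $M$ lies in a submanifold as in (b). So a compact connected real-analytic pseudoconvex $M$ in a compact Kähler manifold either bounds or is Levi flat. For $p\ge3$ the theorem also allows indefinite Levi forms.

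The inequality in (a) is an equality for spheres in $\mathbb C^p$. The metric has to be Kähler: in the Hopf manifold $(\mathbb C^p\setminus\{0\})/(z\sim2z)$ the unit sphere is not homologous to zero. Completeness is needed, as one sees by taking for $X$ a spherical shell in $\mathbb C^p$. Finally, let $\gamma$ be a closed geodesic in an elliptic curve $C$. The hypersurface $\gamma\times\mathbb P^{p-1}$ in $C\times\mathbb P^{p-1}$ has $H\equiv 0$, and neither it nor any of its small perturbations is homologous to zero. So neither condition on $H$ in (b) can be dropped.

Now let $X=\mathbb P^n$, with the Fubini–Study form normalized so that lines have area one. For an algebraic variety $A$ of codimension $p$ which misses $M$, the projective linking number of [HL2] is
$$\operatorname{Link}(M,A)=N\bullet A-\deg A\int_N\omega^p ,$$
where $N$ is any integral chain with boundary $M$. Taking $N=V$, for which the intersection number $V\bullet A$ is nonnegative, we get the argument principle with an explicit constant.

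**COROLLARY 1.3** *If $M\subset\mathbb P^n$ is as in Theorem 1.2 (a) then $\operatorname{Link}(M,A)\ge-\Lambda(M)\deg A$ for every such $A$.*

The proof of Theorem 1.2 starts with a thin complex manifold attached to $M$ and continues it analytically as far as possible. We then bound the volume of the continuation by an integration by parts. This computation is a complex version of A. Ros's proof [R] of the Heintze–Karcher inequality. For domains in Euclidean space the inequality in (a) was obtained by V. Martino and A. Montanari [MM]. Related arguments control the ends of complete Kähler manifolds [NR]. The difficulty here is that the continuation need not be complete and nothing is known about its boundary. We show that it is locally Stein off a divisor, and that this gives the unknown boundary term the right sign. The approximation used for this is modelled on the classical treatment of the Dirichlet problem in convex domains [Gr].

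## 2. Preliminaries

We put $d^c=i(\bar\partial-\partial)$. Let $Z$ be a complex manifold of dimension $p$, possibly with smooth boundary $bZ$, and let $\omega$ be a Kähler form on $Z$. We write $\|\cdot\|$ for $L^2$ norms with respect to $\omega^p$. For a real function $u$ define $\Delta u$ and $E(u)$ by
$$dd^cu\wedge\omega^{p-1}=(\Delta u)\,\omega^p,\qquad E(u)=\int_Z du\wedge d^cu\wedge\omega^{p-1}.$$
Up to positive constant factors, $\Delta$ is the Laplace operator and $E(u)$ is $\|du\|^2$.

Write $dd^cu=(\Delta u)\omega+(dd^cu)^0$. The last form has trace zero, and diagonalizing it at a point gives
$$dd^cu\wedge dd^cu\wedge\omega^{p-2}=\big((\Delta u)^2-|(dd^cu)^0|^2\big)\,\omega^p. \tag{2.1}$$
Here the square of the norm of a trace-free form is the sum of the squares of its eigenvalues divided by $p(p-1)$.

For smooth real functions $g$ and $u$ put
$$J(g,u)=d\big(g\,d^cu\wedge dd^cu\wedge\omega^{p-2}\big).$$
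This form is linear in $g$. Since $d\omega=0$, (2.1) gives
$$J(\chi^2,u)=\chi^2\big((\Delta u)^2-|(dd^cu)^0|^2\big)\omega^p+2\chi\,d\chi\wedge d^cu\wedge dd^cu\wedge\omega^{p-2}. \tag{2.2}$$
The last term is at most a constant times $|\chi||d\chi||du|\big(|\Delta u|+|(dd^cu)^0|\big)\omega^p$. So there is a constant $c$, depending only on $p$, such that
$$J(\chi^2,u)\le\Big(\chi^2(\Delta u)^2-\tfrac12\chi^2|(dd^cu)^0|^2+c|\chi||d\chi||du||\Delta u|+c|d\chi|^2|du|^2\Big)\omega^p. \tag{2.3}$$

Give $bZ$ the boundary orientation. If $\rho$ is a defining function, negative inside, then we may take for $\theta$ the restriction of $d^c\rho$ to $bZ$. In particular, $H\ge0$ if $bZ$ is pseudoconvex.

**LEMMA 2.1** *Let $u$ be smooth on $Z$ and constant on $bZ$, so that the restriction of $d^cu$ to $bZ$ equals $f\theta$ for some function $f$. Then for every smooth $g$ with compact support in $Z$,*
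$$\int_ZJ(g,u)=\int_{bZ}g f^2H\mu .$$

**Proof.** The restriction of $dd^cu$ to $bZ$ is $df\wedge\theta+f\,d\theta$. So the restriction of $d^cu\wedge dd^cu$ is $f^2\theta\wedge d\theta$. Now apply Stokes' theorem. This completes the proof.

The next lemma is a well-known consequence of Lewy's extension theorem.

**LEMMA 2.2** *Let $M$ be as in Theorem 1.2 (a). There is a smooth embedding of $M\times[0,s_0)$ in $X$, equal to the identity on $M\times\{0\}$, such that the image of $M\times(0,s_0)$ is a complex submanifold and $M$ is oriented as its boundary.*

**Proof.** Near a given point, in suitable holomorphic coordinates, $M$ is the graph of a smooth CR map over a hypersurface $\{\rho=0\}$ in $\mathbb C^p$. Choose the sign of $\rho$ so that $d^c\rho$ corresponds to a positive multiple of $\theta$. Since $H>0$, the Levi form of $\rho$ has a positive eigenvalue. By Lewy's theorem [AH] the map extends locally to the side $\rho<0$, holomorphically there and smoothly up to the boundary. The graph of the extension is a complex manifold with boundary in $M$.

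The tangent half-space of this graph at a boundary point is determined by the oriented manifold $M$. Hence, near a common boundary point, two such manifolds are graphs over the same side of the same hypersurface, and they coincide by boundary uniqueness. Since $M$ is compact, finitely many of them, made thin enough, fit together to the required collar. This completes the proof.

We will also need the following case of a theorem of J. King [Ki].

**LEMMA 2.3** *Let $T$ be a current of finite mass on a complex manifold which is a countable sum of currents of integration over Borel subsets of $p$-dimensional complex submanifolds. If $dT=0$ then $T$ is a locally finite sum of currents of integration over $p$-dimensional subvarieties, with positive integer coefficients.*

## 3. The volume estimate in the compact case

We first explain the estimate in the case when $M$ is already known to be the boundary of a compact connected Kähler manifold $Z$. Suppose that $H>0$. Given $\lambda>0$, let $\psi=\psi_\lambda$ solve
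$$\Delta\psi=\lambda\psi\ \text{ on } Z,\qquad \psi=1\ \text{ on } M,$$
and write $d^c\psi=f\theta$ on $M$. Stokes' theorem applied to $\psi\,d^c\psi\wedge\omega^{p-1}$ gives
$$E(\psi)+\lambda\|\psi\|^2=\int_M f\mu. \tag{3.1}$$
Lemma 2.1 with $g=1$, together with (2.1), gives
$$\int_M f^2H\mu\le\lambda^2\|\psi\|^2. \tag{3.2}$$
By the Cauchy–Schwarz inequality,
$$E(\psi)+\lambda\|\psi\|^2\le\Lambda(M)^{1/2}\Big(\int_Mf^2H\mu\Big)^{1/2}\le\lambda\,\Lambda(M)^{1/2}\|\psi\| ,$$
and therefore
$$\|\psi\|^2\le\Lambda(M),\qquad E(\psi)\le\lambda\Lambda(M). \tag{3.3}$$
As $\lambda\to0$, the second inequality forces $\psi_\lambda\to1$, and the first one gives $\int_Z\omega^p\le\Lambda(M)$.

To deduce (3.3) we used only (3.1), (3.2) and the finiteness of $\|\psi\|$. We shall establish these on a manifold $Z$ which is not known to be compact.

## 4. Germs of submanifolds and their continuation

Let $n=\dim_{\mathbb C}X$ and let $\mathcal G$ be the set of all germs of $p$-dimensional complex submanifolds at points of $X$. Let $\varphi\colon\mathcal G\to X$ send each germ to its base point. The germs of any one locally closed submanifold form, by definition, an open subset of $\mathcal G$, which we identify with that submanifold. By the identity theorem $\mathcal G$ is Hausdorff. So $\mathcal G$ is a complex manifold, with uncountably many components in general, and $\varphi$ is a holomorphic immersion. Each component carries the Kähler metric $\varphi^*\omega$, and hence has a countable base.

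**LEMMA 4.1** *Let $W$ be a connected covering space of a component of $\mathcal G$, and denote the induced immersion $W\to X$ again by $\varphi$. For every coordinate ball $B\subset X$ there is a nowhere dense analytic subset $R$ of $\varphi^{-1}(B)$ such that $U=\varphi^{-1}(B)\setminus R$ has a smooth strictly plurisubharmonic exhaustion function.*

**Proof.** Identify $B$ with a ball in $\mathbb C^n$. The set $\varphi^{-1}(B)$ has at most countably many components. Choose a point in each of them. After a generic unitary change of coordinates we may write $\mathbb C^n=\mathbb C^p_z\times\mathbb C^{n-p}_w$ so that $z\circ\varphi$ is locally biholomorphic at all the chosen points. Let $R$ be the critical set of $z\circ\varphi$. It is analytic and nowhere dense.

Let $\mathcal S$ be the sheaf space of germs $(z,h)$ of holomorphic maps from $\mathbb C^p$ to $\mathbb C^{n-p}$. Each component of $\mathcal S$ is the Riemann domain of existence of a holomorphic map, so it is Stein by the theorems of Cartan–Thullen and Oka [GR]. Hence each component of
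$$\mathcal S_B=\{(z,h)\in\mathcal S\colon\ (z,h(z))\in B\}$$
is Stein. Passing to graphs identifies $\mathcal S_B$ with the open subset of $\mathcal G$ formed by the germs at points of $B$ on which $z$ is locally biholomorphic. The set $U$ is the preimage of this subset in $W$. So each component of $U$ is a covering space of a component of $\mathcal S_B$, and a covering space of a Stein manifold is Stein [St]. Since $U$ has at most countably many components, it has the required exhaustion function. This completes the proof.

## 5. Proof of Theorem 1.2, Part 1

Until the last paragraph of Section 7 we assume that $H\ge0$, that $H\not\equiv0$, and that $M$ lies in a locally closed complex submanifold $Y$ of dimension $p$. Since $M$ is oriented, we may shrink $Y$ to a tubular neighbourhood of $M$ which $M$ divides into two sides. The *inner* side is the one which induces the given orientation on $M$.

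Let $W_0$ be the component of $\mathcal G$ which contains $Y$. If $M$ separates $W_0$, put $W=W_0$. If it does not, let $W$ be the infinite cyclic covering of $W_0$ obtained by cutting $W_0$ along $M$ and gluing copies end to end, and identify $Y$ with one of its lifts. In both cases $M$ divides $W$ into two components. Let $Z$ be the closure of the component on the inner side. Then $Z$ is a connected complex manifold with compact boundary $M$. We give it the Kähler form $\varphi^*\omega$, which we denote again by $\omega$. Note that
$$\text{if } M \text{ does not separate } W_0 \text{ then } Z \text{ has infinite volume,} \tag{5.1}$$
since $Z$ then contains infinitely many disjoint copies of $Y$.

For an open set $G$ let $W^{1,2}_0(G)$ be the closure of $C_c^\infty(G)$ in the norm $(E(u)+\|u\|^2)^{1/2}$. Fix a smooth function $\psi^*$ with compact support in $Z$ which equals $1$ on $M$. Given $\lambda\in(0,1)$, let $\psi=\psi_\lambda$ be the function which minimizes
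$$E(u)+\lambda\|u\|^2\qquad\big(u\in\psi^*+W^{1,2}_0(Z\setminus M)\big).$$
Truncation at $0$ and $1$ preserves this class and does not increase the functional, so $0\le\psi\le1$. By elliptic regularity $\psi$ is smooth up to $M$. It satisfies $\Delta\psi=\lambda\psi$ on $Z$ and $\psi=1$ on $M$. Write $d^c\psi=f\theta$ on $M$. Since $\psi\le1$ we have $f\ge0$.

Consider the expression
$$\int_Z\big(du\wedge d^c\psi\wedge\omega^{p-1}+\lambda u\psi\,\omega^p\big).$$
For $u=\psi^*$ it equals $\int_Mf\mu$ by Stokes' theorem. For $u=\psi-\psi^*$ it vanishes, because $\psi$ is the minimizer. Adding the two equalities shows that (3.1) holds on $Z$.

## 6. The form $J(g,\psi)$

In this section we prove (3.2) on $Z$. The main step is local in $X$. By a *cutoff over* a coordinate ball $B\subset X$ we mean a function on $Z$ of the form
$$\chi=\sigma\cdot(\kappa\circ\varphi),$$
where $\kappa\in C_c^\infty(B)$ and $\sigma$ is a smooth function on $Z$ which vanishes near $M$ and equals $1$ outside a compact subset of $Z$. Both $\chi$ and $d\chi$ are bounded, although the support of $\chi$ need not be compact. We extend $\chi$ by zero to $W$.

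**LEMMA 6.1** *Let $\chi$ be a cutoff over $B$. Then $\chi\,dd^c\psi\in L^2(Z)$, the form $J(\chi^2,\psi)$ is integrable, and*
$$\int_ZJ(\chi^2,\psi)\ge0 .$$

**Proof.** Let $R$ and $U$ be as in Lemma 4.1. Choose a second cutoff $\chi_1$ over $B$ which equals $1$ near the support of $\chi$. Put $v=\chi_1\psi$, extended by zero to a smooth function on $W$.

The function $\psi$ is a $W^{1,2}$ limit of smooth functions with compact support in $Z$. Multiplying these by $\chi_1$ shows that $v\in W^{1,2}_0(\varphi^{-1}(B))$. The analytic set $R$ has locally finite Hausdorff measure of real codimension two, and hence zero capacity. It follows that
$$v\in W_0^{1,2}(U). \tag{6.1}$$

By Lemma 4.1 we can exhaust $U$ by an increasing sequence of relatively compact open sets $G_j$ with smooth strictly pseudoconvex boundaries. Let $v_j$ be the orthogonal projection of $v$ onto $W_0^{1,2}(G_j)$ with respect to the norm $(E(u)+\lambda\|u\|^2)^{1/2}$. By (6.1),
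$$v_j\to v\quad\text{in } W^{1,2}(U). \tag{6.2}$$
On $G_j$ we have $(\Delta-\lambda)v_j=(\Delta-\lambda)v$, and the right side is smooth on $\overline{G_j}$. So $v_j$ is smooth on $\overline{G_j}$ and vanishes on $bG_j$. Near the support of $\chi$ we have $v=\psi$, and therefore
$$\Delta v_j=\lambda v_j\quad\text{on } G_j\cap\operatorname{supp}\chi. \tag{6.3}$$
Since $bG_j$ is pseudoconvex, Lemma 2.1 gives
$$\int_{G_j}J(\chi^2,v_j)\ge0. \tag{6.4}$$

Let $\beta_j$ be the form which equals $\chi\,dd^cv_j$ on $G_j$ and zero elsewhere. By (2.3) and (6.2)–(6.4) the forms $\beta_j$ are bounded in $L^2(U)$. On each relatively compact open subset of $U$ they converge to $\chi\,dd^c\psi$ in the sense of distributions. Hence $\chi\,dd^c\psi\in L^2(U)$, and $\beta_j\to\chi\,dd^c\psi$ weakly in $L^2(U)$. Since $R$ has measure zero, (2.2) shows that $J(\chi^2,\psi)$ is integrable on $Z$.

Let $\beta_j^0$ be the trace-free part of $\beta_j$. By (2.2) and (6.3), the inequality (6.4) reads
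$$\|\beta_j^0\|^2\le\lambda^2\|\chi v_j\|^2+2\int_U d\chi\wedge d^cv_j\wedge\beta_j\wedge\omega^{p-2}.$$
The left side is lower semicontinuous under weak convergence. By (6.2), $\chi v_j\to\chi\psi$ and $d\chi\wedge d^cv_j\to d\chi\wedge d^c\psi$ strongly in $L^2$, so the right side converges. In the limit we obtain
$$\|\chi(dd^c\psi)^0\|^2\le\lambda^2\|\chi\psi\|^2+2\int_Z\chi\,d\chi\wedge d^c\psi\wedge dd^c\psi\wedge\omega^{p-2}.$$
By (2.2) this is the required inequality. This completes the proof.

**LEMMA 6.2** *The inequality (3.2) holds on $Z$.*

**Proof.** Choose smooth functions $\sigma_0,\sigma$ on $Z$ with values in $[0,1]$ such that $\sigma_0^2+\sigma^2=1$, $\sigma_0$ has compact support, and $\sigma$ vanishes near $M$. Let $\varepsilon>0$. Since $X$ is complete, there is an $\eta\in C_c^\infty(X)$ with $0\le\eta\le1$ and $|d\eta|\le\varepsilon$ which equals $1$ on $\varphi(\operatorname{supp}\sigma_0)$. If $X$ is compact we can take $\eta=1$.

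Write $\eta^2=\kappa_1^2+\dots+\kappa_m^2$, where each $\kappa_k$ is smooth and has compact support in a coordinate ball. Then $\chi_k=\sigma\cdot(\kappa_k\circ\varphi)$ is a cutoff over that ball, and
$$(\eta\circ\varphi)^2=\sigma_0^2+\chi_1^2+\dots+\chi_m^2 .$$
Since $J(g,\psi)$ is linear in $g$, Lemmas 6.1 and 2.1 give
$$\int_ZJ\big((\eta\circ\varphi)^2,\psi\big)\ \ge\ \int_ZJ(\sigma_0^2,\psi)=\int_Mf^2H\mu .$$
As $\varphi$ is an isometric immersion, we have $|d(\eta\circ\varphi)|\le\varepsilon$. So by (2.3) the left side is at most
$$\lambda^2\|\psi\|^2+c\,\varepsilon\lambda\|d\psi\|\,\|\psi\|+c\,\varepsilon^2\|d\psi\|^2 .$$
Letting $\varepsilon\to0$ completes the proof.

## 7. Proof of Theorem 1.2, Part 2

We claim that there is a constant $K$, independent of $\lambda$, such that
$$\|\psi_\lambda\|^2\le K,\qquad E(\psi_\lambda)\le K\lambda\qquad(0<\lambda<1). \tag{7.1}$$
If $H>0$ this follows from (3.1) and (3.2) as in Section 3, with $K=\Lambda(M)$.

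If $H$ has zeros we argue as follows, denoting by $c$ various positive constants independent of $\lambda$. Let $Q\subset Z$ be a compact collar of $M$. On $Q$ write $1-\psi=h+w$, where $\Delta w=-\lambda\psi$ and $w=0$ on $bQ$. Since $0\le\psi\le1$, elliptic estimates give $|dw|\le c\lambda$ on $Q$. The function $h$ is harmonic, nonnegative and vanishes on $M$.

By Harnack's inequality, the values of $h$ on a connected hypersurface parallel to $M$ in the interior of $Q$ are comparable to each other. Between this hypersurface and $M$, compare $h$ with the harmonic function equal to $1$ on the former and to $0$ on the latter. By Hopf's lemma it follows that the normal derivatives of $h$ at any two points of $M$ are comparable. Consequently,
$$\max_Mf\le c\big(\min_Mf+\lambda\big).$$
Since $H\ge0$ and $\int_MH\mu>0$, (3.2) gives $\min_Mf\le c\lambda\|\psi\|$. Now (3.1) implies that
$$E(\psi)+\lambda\|\psi\|^2\le c\lambda(\|\psi\|+1),$$
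and (7.1) follows.

The manifold $Z$ is connected, $\psi_\lambda=1$ on $M$, and $E(\psi_\lambda)\to0$ as $\lambda\to0$. The Poincaré inequality, applied on compact connected subdomains which contain $M$, shows that $\psi_\lambda\to1$ in $L^2_{\rm loc}(Z)$. By (7.1),
$$\int_Z\omega^p\le K, \tag{7.2}$$
and $\psi_\lambda\to1$ weakly in $L^2(Z)$. In particular, by (5.1), $M$ separates $W_0$, and $Z\subset\mathcal G$.

By (7.2), $T=\varphi_*[Z]$ is a current of finite mass on $X$. To compute its boundary, let $\alpha$ be a smooth compactly supported form of degree $2p-1$ on $X$. For $u\in\psi^*+C_c^\infty(Z\setminus M)$, Stokes' theorem gives
$$\int_Z du\wedge\varphi^*\alpha+\int_Zu\,\varphi^*d\alpha=\int_M\alpha .$$
The forms $\varphi^*\alpha$ and $\varphi^*d\alpha$ are bounded, so by (7.2) they belong to $L^2(Z)$. The equality therefore holds also for $u=\psi_\lambda$. Letting $\lambda\to0$ and using (7.1), we get $T(d\alpha)=\int_M\alpha$. That is,
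$$dT=[M].$$

By Lemma 2.3, on $X\setminus M$ the current $T$ is a sum of currents of integration over varieties with positive integer coefficients. These coefficients equal $1$. Indeed, $Z$ is covered by countably many submanifolds of $X$, and the set of points at which two of them meet and define different germs has $2p$-dimensional measure zero. So $\varphi$ is injective on $Z$ outside a set of measure zero. Also, $T$ has no mass on $M$. Hence $T=[V]$, where $V=\overline{\varphi(Z)}\setminus M$ is a closed subvariety of $X\setminus M$, and $\int_V\omega^p\le K$. This proves (b), and it proves (a) in the case when $M$ lies in a complex submanifold of dimension $p$.

To prove (a) in general, let $Y$ be the open collar given by Lemma 2.2 and let $M_s\subset Y$ be the image of $M\times\{s\}$. For small $s>0$ the Levi curvature of $M_s$ is positive, and $\Lambda(M_s)\to\Lambda(M)$ as $s\to0$. By what we have proved, $M_s$ separates the component of $\mathcal G$ which contains $Y$. Its closed inner side $Z_s$ satisfies
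$$\int_{Z_s}\omega^p\le\Lambda(M_s),\qquad d\,\varphi_*[Z_s]=[M_s].$$
As $s$ decreases, $Z_s$ grows only by the part of $Y$ swept out by $M_s$. So the union $Z$ of the sets $Z_s$ satisfies $\int_Z\omega^p\le\Lambda(M)$ and $d\,\varphi_*[Z]=[M]$. As before, $\varphi_*[Z]=[V]$ for a variety $V$. This completes the proof of Theorem 1.2.

## 8. Proof of Theorem 1.1

The first assertion is a special case of Theorem 1.2 (a). To prove the second one, we keep the notation of the last paragraph and fix a small $s>0$. Let $V_s$ be the variety bounded by $M_s$.

Let $\widehat{\mathcal G}$ be the set of all irreducible germs of $p$-dimensional analytic sets at points of $X$. It is a Hausdorff normal complex space. The irreducible germs of any one analytic set form an open subset of it, which is the normalization of that set. The manifold $\mathcal G$ is the complement in $\widehat{\mathcal G}$ of a nowhere dense analytic subset, and such a subset disconnects no connected open set. So the closure $\widehat Z$ of $Z_s$ in $\widehat{\mathcal G}$ is a closed domain whose boundary is $M_s$.

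The set $\widehat Z$ is compact. To see this, note that each point of $X$ misses at least one of $M_s$ and $M_{s/2}$. It therefore has a neighbourhood in which $\varphi(Z_s)$ is contained in an analytic set of pure dimension $p$, namely $V_s$ or $V_{s/2}$. The part of $\widehat Z$ over this neighbourhood is a closed subset of the normalization of that set. Normalization maps are proper and $X$ is compact, so $\widehat Z$ is compact.

Now attach to $\widehat Z$ the part of the collar between $M_s$ and $M$, and resolve the singularities, all of which lie outside the collar. We obtain a compact complex manifold with smooth strictly pseudoconvex boundary $M$. The boundary of any such manifold admits a CR embedding in some $\mathbb C^N$ [Ko], [BM]. This completes the proof.

## REFERENCES

[AH] A. Andreotti and C. D. Hill: E. E. Levi convexity and the Hans Lewy problem, I. Ann. Scuola Norm. Sup. Pisa 26 (1972) 325–363

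[AW] H. Alexander and J. Wermer: Linking numbers and boundaries of varieties. Ann. Math. 151 (2000) 125–150

[BM] L. Boutet de Monvel: Intégration des équations de Cauchy–Riemann induites formelles. Séminaire Goulaouic–Lions–Schwartz 1974–1975, Exposé 9

[D] T.-C. Dinh: Sur la caractérisation du bord d'une chaîne holomorphe dans l'espace projectif. Bull. Soc. Math. France 127 (1999) 519–539

[DH] P. Dolbeault and G. Henkin: Chaînes holomorphes de bord donné dans $\mathbb{CP}^n$. Bull. Soc. Math. France 125 (1997) 383–445

[Gl] J. Globevnik: The argument principle and holomorphic extendibility. J. Anal. Math. 94 (2004) 385–395

[Gr] P. Grisvard: *Elliptic Problems in Nonsmooth Domains.* Pitman, Boston, 1985

[GR] R. C. Gunning and H. Rossi: *Analytic Functions of Several Complex Variables.* Prentice-Hall, Englewood Cliffs, 1965

[HL1] F. R. Harvey and H. B. Lawson, Jr.: On boundaries of complex analytic varieties, I. Ann. Math. 102 (1975) 223–290

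[HL2] F. R. Harvey and H. B. Lawson, Jr.: Projective linking and boundaries of positive holomorphic chains in projective manifolds, Parts I and II. arXiv:math/0512379, arXiv:math/0608029

[Ki] J. R. King: The currents defined by analytic varieties. Acta Math. 127 (1971) 185–220

[Ko] J. J. Kohn: The range of the tangential Cauchy–Riemann operator. Duke Math. J. 53 (1986) 525–545

[MM] V. Martino and A. Montanari: Integral formulas for a class of curvature PDE's and applications to isoperimetric inequalities and to symmetry problems. Forum Math. 22 (2010) 255–267

[NR] T. Napier and M. Ramachandran: Structure theorems for complete Kähler manifolds and applications to Lefschetz type theorems. Geom. Funct. Anal. 5 (1995) 809–851

[R] A. Ros: Compact hypersurfaces with constant higher order mean curvatures. Rev. Mat. Iberoamericana 3 (1987) 447–453

[Ro] H. Rossi: Attaching analytic spaces to an analytic space along a pseudoconcave boundary. Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, Berlin, 1965, 242–256

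[Sa1] F. Sarkis: CR-meromorphic extension and the nonembeddability of the Andreotti–Rossi CR structure in the projective space. Internat. J. Math. 10 (1999) 897–915

[Sa2] F. Sarkis: Problème de Plateau complexe dans les variétés kählériennes. Bull. Soc. Math. France 130 (2002) 169–209

[St] K. Stein: Überlagerungen holomorph-vollständiger komplexer Räume. Arch. Math. 7 (1956) 354–361
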